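# Global symplectic reflection algebras and the Dolgushev–Etingof conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ramadoss and Tang identified the Hochschild (co)homology of the Dunkl quantization of $M/\mathbb Z_2$, with formal Dunkl parameter, with Chen–Ruan cohomology. We extend this to every finite group and, for the crossed product, to every complex value of the parameter. We also construct and classify these algebras, and prove the Dolgushev–Etingof unobstructedness conjecture. The results hold for closed symplectic manifolds and for smooth affine symplectic varieties.

## 1. Results

### 1.1. Setting

Let $(M,\omega)$ be connected of dimension $2n$, with Poisson bivector $\pi$. We treat two cases together.

- *Smooth case:* $M$ is a closed symplectic manifold and $\mathcal O=C^\infty(M,\mathbb C)$.
- *Affine case:* $M$ is a smooth affine complex symplectic variety and $\mathcal O=\mathbb C[M]$.

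Let $G$ be any finite group acting faithfully on $M$ and preserving $\omega$. Put $A=\mathcal O\rtimes G$ and $K=\mathbb C((\hbar))$.

A *sector* is a connected component $Z$ of $I=\bigsqcup_{g\in G}M^g$. It is a symplectic submanifold of even codimension $\ell(Z)$, and it is called *twisted* if $\ell(Z)>0$. Along $Z$ we have $TM=TZ\oplus N_Z$ and correspondingly $\pi=\pi_Z+\pi_Z^\perp$. With the grading used in [DE, RT], put
$$H^k_{CR}=\Big(\bigoplus_Z H^{k-\ell(Z)}(Z,\mathbb C)\Big)^G,\qquad \beta=\sum_k\dim H^k_{CR}.$$
Thus $H^2_{CR}=H^2(M)^G\oplus\mathfrak c$, where $\mathfrak c$ is the space of $G$-invariant complex functions on the set of sectors of codimension two.

A *quantization* is an associative product $m=m_0+\hbar m_1+\cdots$ on $A[[\hbar]]$, with unit $1$, such that:

- $m_0$ is the product of $A$, and in the smooth case all $m_r$ are continuous;
- for $f,f'\in\mathcal O$, the coefficient of $1\in G$ in $m_1(f,f')-m_1(f',f)$ is $\{f,f'\}$.

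Equivalences are isomorphisms congruent to the identity modulo $\hbar$, again with continuous coefficients in the smooth case.

By Lemma 5 below, the Hochschild class of $m_1$ is $\pi+\sum_{\ell(Z)=2}c(Z)\pi_Z^\perp$ for a unique $c\in\mathfrak c$. We abbreviate this class to $\pi+c$ and call $c$ the *Dunkl parameter*.

A $G$-invariant Fedosov product on $\mathcal O[[\hbar]]$ always exists [F, DE], and gives a quantization with $c=0$. If $M$ is a vector space with a linear action, the symplectic reflection algebra of [EG] is a quantization with parameter $c$. Its relations are
$$[u,v]=\hbar\Big(\pi(u,v)+\sum_s c(s)\,\pi^\perp_{M^s}(u,v)\,s\Big),\qquad u,v\in M^*, \tag{1}$$
where $s$ runs over the symplectic reflections.

### 1.2. Main theorems

Hochschild complexes are completed in $\hbar$, as in [DE, RT]; see §2.1.

**Theorem A.** *Let $m$ be any quantization, with any Dunkl parameter, and let $\mathcal A=(A((\hbar)),m)$. Then*
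$$HH_k(\mathcal A)\cong H^{2n-k}_{CR}\otimes K,\qquad HH^k(\mathcal A)\cong H^k_{CR}\otimes K .$$
*Moreover, $\dim_K HP(\mathcal A)=\beta$, and cap product with a suitable $2n$-cycle $\theta$ is an isomorphism $HH^k(\mathcal A)\to HH_{2n-k}(\mathcal A)$.*

**Theorem B.** *Let $\mathcal A$ be as in Theorem A, or let $\mathcal A=\mathcal O^G((\hbar))$ with a $G$-invariant Fedosov product.*

1. *Deformations of $\mathcal A$ are unobstructed. There is a universal formal deformation, and its base is the ring of formal power series on $HH^2(\mathcal A)\cong H^2_{CR}\otimes K$.*
2. *For every deformation $\mathcal A_R$ over a complete local Noetherian $K$-algebra $R$ with residue field $K$,*
$$HH_k(\mathcal A_R)\cong H^{2n-k}_{CR}\otimes R,\qquad HH^k(\mathcal A_R)\cong H^k_{CR}\otimes R .$$

**Theorem C.** *There is a family of quantizations $m^y$, indexed by*
$$y\in\mathcal P=\mathfrak c\oplus\hbar H^2_{CR}[[\hbar]],$$
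*that contains exactly one member of each equivalence class. The Dunkl parameter of $m^y$ is $y(0)$. In particular, every $c\in\mathfrak c$ occurs. Each $\hbar$-coefficient of $m^c$ is polynomial in $c$.*

Section 7 gives consequences for traces and for ordinary symplectic reflection algebras.

### 1.3. Previous results and what is new

The best previous results that I know are the following.

- **Parameter zero.** The (co)homology for invariant star products was computed in [AFLS] for vector spaces, in [DE] in the affine case, and in [NPPT, PPTT] in the smooth case.
- **The conjecture.** Dolgushev and Etingof conjectured that deformations of these algebras are unobstructed [DE, Conjecture 1].
- **Cotangent bundles.** Etingof [E] proved the conjecture for cotangent bundles of global quotients. Vitanov extended this to sheaves and computed their Hochschild homology for formal parameters [V2, V3]. The general conjecture is described as unproved in [V1].
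- **The group $\mathbb Z_2$.** Halbout and Tang [HT1] constructed the deformations in the directions $\mathfrak c$. Ramadoss and Tang computed their (co)homology for a formal parameter [RT, Theorems 4 and 5], and proposed $A_n$ singularities as the next case.
- **Vector spaces.** The (co)homology of symplectic reflection algebras is known for generic $c$ [EG, Theorem 1.8], and for all $c$ when $G=S_n\wr\mathbb Z_r$ [BDMN].

Theorem B(1) proves the Dolgushev–Etingof conjecture. Theorems A and C impose no restriction on $G$, on the intersections of the fixed loci, or on $c$, and they require no polarization.

The two theorems of [RT] are a special case of Theorem B(2). Their algebra is a deformation of $C^\infty(M)^{\mathbb Z_2}((\hbar_1))$ over $K[[\hbar_2]]$, with $\hbar_2$ then inverted [RT, §3.1.4]. Our proofs are independent of [RT]. In particular, they avoid the identification $Rj_*K\cong K$ in [RT, §4.4], where $j$ is the inclusion of the free locus. That identification fails because $R^1j_*K\neq0$ along a fixed component of real codimension two.

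We do not determine the cup product or an explicit index density. The parametrization in Theorem C depends on choices.

**Methods and credit.** The proof of Theorem B follows the Bogomolov–Tian–Todorov pattern, using Deligne's length count and the $T^1$-lifting argument of Ran and Kawamata. Noncommutative versions appear in [KKP, TV]. We also use Brylinski's complex [Br] and Getzler's Gauss–Manin connection [Ge]. The additional ingredient is that the Dunkl term strictly raises the codimension of sectors. This bounds the homology for every $c$, and it makes Kuranishi's formal series polynomial in $c$ at each order in $\hbar$.

## 2. Homological tools

### 2.1. Complexes and operations

Put $\bar A=A/\mathbb C1$, $C_k=A\otimes\bar A^{\otimes k}$ and $C^k=\operatorname{Hom}(\bar A^{\otimes k},A)$. In the smooth case we use completed projective tensor products and continuous maps. From then on, $C_k$ and $C^k$ are treated as abstract vector spaces. The same conventions apply to $\mathcal O^G$.

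For a vector space $V$, put $V_R=V[[\hbar]]$ if $R=\mathbb C[[\hbar]]$. Put $V_R=V((\hbar))\otimes_KR$ if $R$ is a finite-dimensional local $K$-algebra. For complete local $K$-algebras take the inverse limit.

A product over $R$ is an element $m\in m_0+C^2_R$ with Gerstenhaber bracket $[m,m]=0$. Its Hochschild complexes are $(C_{\bullet,R},b_m)$ and $(C^\bullet_R,\delta_m=[m,-])$. Its periodic cyclic homology $HP$ is the homology of the $\mathbb Z/2$-graded complex
$$P_R=\prod_{k\ge0}C_{k,R},\qquad\text{with differential } b_m+\mathsf B,$$
where $\mathsf B$ is Connes' operator. Equivalences act by $m\mapsto e^{\operatorname{ad}X}m$, where $X\in C^1_R$ vanishes modulo the maximal ideal.

A $p$-cochain $D$ acts on chains by the Lie derivative $L_D$, normalized so that $b_m=L_m$. It also acts by the cap product
$$\iota_D(a_0\otimes\cdots\otimes a_k)=a_0D(a_1,\dots,a_p)\otimes a_{p+1}\otimes\cdots\otimes a_k.$$
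We use the following standard identities ([Ge]; see [TV, §4]). There is a degree-preserving operator $S_D$, linear in the $2$-cochain $D$, such that
$$L_D=\pm[b_m+\mathsf B,\ \iota_D+S_D]\qquad\text{if }\delta_mD=0. \tag{2}$$
On Hochschild homology,
$$L_\alpha=\pm[\mathsf B,\iota_\alpha],\qquad [L_\alpha,\iota_\xi]=\pm\iota_{[\alpha,\xi]}. \tag{3}$$
These identities come from universal finite formulas, so they hold for our complexes. The signs will not matter.

### 2.2. Periodic cyclic homology

Fix a product $m$ over $R$ and drop both from the notation. Define subcomplexes $F^p=bC_p\oplus\prod_{k\ge p}C_k$ of $P$.

**Lemma 1.** *Suppose $HH_k=0$ for $k>2n$. Then $HP=H(P/F^{2n+1})$. If in addition $HH_\bullet$ is finite-dimensional over $K$, then $\dim_K HP\le\dim_K HH_\bullet$. In case of equality, $HP_0\to HH_0$ is surjective.*

*Proof.* The quotient $F^p/F^{p+1}$ is the two-term complex $b:C_p/bC_{p+1}\to bC_p$, whose homology is $HH_p$. The filtration is complete, so $F^{2n+1}$ is acyclic. The remaining claims follow from the spectral sequence of the finite filtration on $P/F^{2n+1}$, which degenerates in case of equality. ∎

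The next lemma is the rigidity theorem of Goodwillie and Getzler.

**Lemma 2.** *Let $R=K[t]/t^N$, or let $R=\mathbb C[[t]]$ with $t=\hbar$. For any product over $R$, the complex $P_R$ is isomorphic to the constant family with fibre $P_R/tP_R$. The isomorphism is the identity modulo $t$.*

*Proof.* The cochain $D=t\partial_tm$ is a cocycle divisible by $t$, and $[t\partial_t,b_m+\mathsf B]=L_D$. By (2), for the appropriate sign,
$$\nabla=t\partial_t\pm(\iota_D+S_D)$$
commutes with $b_m+\mathsf B$. It acts on $t^jP_R/t^{j+1}P_R$ as multiplication by $j$. Hence every element of $P_R/tP_R$ has a unique lift to $\ker\nabla$. By uniqueness this lifting is a chain map. Its $t$-adically continuous $R$-linear extension is the required isomorphism. ∎

### 2.3. Perturbation in two steps

A *contraction* of $(V,\partial)$ onto $(W,\partial_W)$ consists of chain maps $i:W\to V$ and $p:V\to W$ and a homotopy $h$, with
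$$pi=1,\qquad 1-ip=\partial h+h\partial,\qquad h^2=0,\quad hi=0,\quad ph=0.$$
Every complex over a field contracts onto its homology, with $p$ sending each cycle to its class.

We use the perturbation lemma [Cr]. Suppose $(\partial+\epsilon)^2=0$ and $h\epsilon$ is nilpotent or adically small. Then
$$i'=(1+h\epsilon)^{-1}i,\qquad p'=p(1+\epsilon h)^{-1},\qquad h'=(1+h\epsilon)^{-1}h$$
is a contraction of $(V,\partial+\epsilon)$ onto $(W,\partial_W+p\epsilon i')$.

Now let $\partial=\partial_0+\hbar\partial_1+\cdots$ be a differential on $V[[\hbar]]$, with $V$ graded. Put $H=H(V,\partial_0)$. Let $d$ be the differential on $H$ induced by $\partial_1$, and put $E=H(H,d)$. Assume $E$ is finite-dimensional. Choose contractions $(i,p,h)$ of $(V,\partial_0)$ onto $H$, and $(j,q,\kappa)$ of $(H,d)$ onto $E$.

**Lemma 3.**

(a) *The homology of $V[[\hbar]]$ vanishes in every degree where $H$ vanishes. In each degree, $\dim_KH(V((\hbar)))\le\dim E$.*

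(b) *Suppose equality holds in every degree. Then every $\partial_0$-cycle with $d$-closed class is the constant term of a $\partial$-cycle. There is also a contraction $(\mathbf i,\mathbf p,\mathbf h)$ of $V((\hbar))$ onto $(E((\hbar)),0)$ such that $\mathbf i$, $\mathbf p$ and $\hbar\mathbf h$ are power series in $\hbar$, with constant terms $ij$, $qp$ and $i\kappa p$.*

*Proof.* Perturbing the first contraction gives a contraction $(i',p',h')$ of $V[[\hbar]]$ onto $(H[[\hbar]],\hbar d')$, where $d'\equiv d$ modulo $\hbar$. Perturbing the second gives a contraction $(j',q',\kappa')$ of $(H[[\hbar]],d')$ onto a complex $(E[[\hbar]],d'')$. This proves (a).

Equality forces $d''=0$. The composite contraction is then
$$\mathbf i=i'j',\qquad \mathbf p=q'p',\qquad \mathbf h=h'+\hbar^{-1}i'\kappa'p'.$$
Finally, suppose $\partial_0v=0$ and $d[v]=0$. Write $[v]=jw+du$. Then $i'(j'w+d'u)+\partial hv$ is a $\partial$-cycle with constant term $v$. ∎

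## 3. The classical limit

We use two known forms of the equivariant Hochschild–Kostant–Rosenberg theorem.

**Homology** ([BN, Po] in the smooth case, [BDN, Po] in the affine case). The map
$$fg\otimes a_1\otimes\cdots\otimes a_k\longmapsto\tfrac1{k!}\,f\,da_1\wedge\cdots\wedge da_k\big|_{M^g}$$
induces an $\mathcal O$-linear isomorphism $H_k(\mathcal O,\mathcal Og)\cong\Omega^k(M^g)$. Together these give
$$HH_\bullet(A)\cong\Omega^\bullet(I)_G\cong\Omega^\bullet(I)^G.$$
The operator $\mathsf B$ becomes the de Rham differential, and $HP(A)\cong H^\bullet(I)^G$ has dimension $\beta$.

**Cohomology** ([NPPT, HT2] and [PPTT, Theorem IV] in the smooth case, [GK, An] in the affine case). Restriction of cochains gives $HH^p(A)\cong\big(\bigoplus_sH^p(\mathcal O,\mathcal Os)\big)^G$. For a cocycle $D_s\cdot s$ with values in $\mathcal Os$, put
$$\operatorname{Alt}D_s(a_1,\dots,a_p)=\sum_\sigma\operatorname{sgn}(\sigma)D_s(a_{\sigma1},\dots,a_{\sigma p}).$$
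The values of $\operatorname{Alt}D_s$ on $M^s$ define a polyvector field along $M^s$. This gives
$$HH^p(A)\cong\Big(\bigoplus_Z\Gamma\big(Z,\wedge^{p-\ell(Z)}TZ\otimes\wedge^{\ell(Z)}N_Z\big)\Big)^G. \tag{4}$$
In coordinates where $s$ has eigenvalues $\lambda_r$, this is the usual computation with the Koszul differential $\sum_r(1-\lambda_r)x_r\partial_r\wedge$.

Thus $HH_\bullet(A)$ and $HH^\bullet(A)$ are graded by the codimension $\ell$. The twisted classes in $HH^2(A)$ are the invariant sums $\gamma=\sum_{\ell(Z)=2}f_Z\pi_Z^\perp$, where $f_Z$ is a function on $Z$.

**Lemma 4.**

(a) *The map $\xi\mapsto\iota_\xi\omega^n$ is an isomorphism $HH^p(A)\to HH_{2n-p}(A)$ preserving $\ell$.*

(b) *On forms on $Z$, the operator $\iota_\pi$ is contraction with $\pi_Z$.*

(c) *If $\gamma\in HH^2(A)$ is twisted, then $\iota_\gamma$ strictly raises $\ell$.*

*Proof.* Let $Z\subset M^g$ be a sector. By extension and averaging, every form on $Z$ is a finite sum of forms
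$$\alpha=f\,da_1\wedge\cdots\wedge da_k|_{M^g},$$
where $f$ vanishes on the other components of $M^g$, and the $a_r$ are invariant under all elements of $G$ fixing $Z$ pointwise. Since the $a_r$ commute with $fg$, the form $\alpha$ is represented by the cycle $\sum_\sigma\operatorname{sgn}(\sigma)\,fg\otimes a_{\sigma1}\otimes\cdots\otimes a_{\sigma k}$. Its cap product with a $p$-cocycle $D_s\cdot s$ is therefore the form
$$\sum_{|S|=p}\pm\, f\cdot g\big(\operatorname{Alt}D_s(a_S)\big)\,da_{S^c}\Big|_{M^{gs}}. \tag{5}$$
Here $S\subset\{1,\dots,k\}$ and the signs are the shuffle signs.

(a) For $g=1$, formula (5) is contraction followed by restriction to $M^s$. For each sector $W$, the splitting $TW\oplus N_W$ is symplectic. Hence contraction with $\omega^n$ identifies $\wedge^{p-\ell}TW\otimes\wedge^\ell N_W$ with $\wedge^{2n-p}T^*W$. Now use (4).

(b) Take $s=1$. The $da_r$ vanish on $N_Z$, so $\{a_r,a_{r'}\}|_Z$ is the Poisson bracket of the restrictions to $Z$.

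(c) The map $\Omega^k(M^g)\to\Omega^{k-2}(M^{gs})$ given by (5) is $\mathcal O$-linear. The ideal of $Z$ annihilates $\alpha$, so the image of $\alpha$ vanishes outside $Z$.

Let $W$ be a component of $M^{gs}$. The set $W\cap Z$ is a union of components of $M^{\langle g,s\rangle}$, so it is either all of $W$ or nowhere dense in $W$. Thus the image can be nonzero on $W$ only if $W\subset Z$.

It remains to exclude $W=Z$. In that case $s$ fixes $Z$ pointwise, so the $a_r$ are $s$-invariant. Their differentials then vanish on the normal bundle of $M^s$. Since $\gamma$ is a normal bivector, $\operatorname{Alt}D_s(a_r,a_{r'})$ vanishes on $M^s\supset Z$. So (5) vanishes on $Z$. ∎

**Lemma 5.** *Let $\gamma,\gamma'\in HH^2(A)$ be twisted.*

(a) *$L_\pi$ preserves $\ell$, and $H_k(HH_\bullet(A),L_\pi)\cong H_{CR}^{2n-k}$. The operator $L_\gamma$ strictly raises $\ell$.*

(b) *The isomorphism of Lemma 4(a) carries $[\pi,-]$ and $[\gamma,-]$ to $L_\pi$ and $L_\gamma$, up to a common sign in each degree.*

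(c) *$[\gamma,\gamma']=0$. Moreover, $[\pi+\gamma,\pi+\gamma]=0$ if and only if $\gamma\in\mathfrak c$.*

*Proof.* (a) By (3) and Lemma 4(b), $L_\pi$ acts on each sector as the Brylinski differential $\pm[d_{dR},\iota_{\pi_Z}]$. The symplectic star operator identifies its degree $k$ homology with $H^{\dim Z-k}(Z)$ [Br]. In the affine case we also use Grothendieck's comparison theorem. The claim about $L_\gamma$ follows from (3) and Lemma 4(c), since $\mathsf B$ preserves $\ell$.

(b) We have $L_\pi\omega^n=0$ because $d\omega^{n-1}=0$. We have $L_\gamma\omega^n=0$ because twisted sectors carry no forms of degree $2n-1$. Apply the second identity in (3) to $\omega^n$.

(c) By (a) and (b), $[\gamma,\gamma']$ has only components with $\ell\ge4$. By (4), $HH^3(A)$ has no such components, so $[\gamma,\gamma']=0$. The last equation therefore reduces to $[\pi,\gamma]=0$. Under duality and the star operator, $f_Z\pi_Z^\perp$ corresponds to a nonzero constant multiple of $f_Z$. So the equation says that every $f_Z$ is constant. ∎

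Associativity of a quantization implies that the class of $m_1$ has zero bracket with itself. Part (c) therefore justifies the definition of the Dunkl parameter.

## 4. Proof of Theorem A

Let $m$ have Dunkl parameter $c$. Apply Lemma 3 to $(C_\bullet[[\hbar]],b_m)$. Here $H=HH_\bullet(A)$ and $d=L_\pi+L_c$.

**Upper bound.** Filter $H$ by $\ell$. By Lemma 5(a), the associated graded differential is $L_\pi$. Hence
$$\dim_KHH_k(\mathcal A)\le\dim E_k\le\dim H_{CR}^{2n-k}. \tag{6}$$

**Lower bound.** By Lemma 2, $HP(A[[\hbar]],m)\cong HP(A)[[\hbar]]$ is free of rank $\beta$. By Lemma 3(a), Hochschild homology vanishes above degree $2n$, over both $\mathbb C[[\hbar]]$ and $K$.

By Lemma 1, over either ring $HP$ is computed by $P/F^{2n+1}$. This quotient involves only finitely many chain groups, so its formation commutes with inverting $\hbar$. Therefore
$$HP(\mathcal A)=HP(A[[\hbar]],m)[\hbar^{-1}], \tag{7}$$
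which has dimension $\beta$. Lemma 1 now gives $\beta\le\sum_k\dim_KHH_k(\mathcal A)$.

It follows that all inequalities in (6) are equalities. This proves the homology statement, and shows that Lemma 3(b) applies to chains.

**Duality.** We saw that $(L_\pi+L_c)\omega^n=0$. By Lemma 3(b), there is a $b_m$-cycle $\theta\in C_{2n}[[\hbar]]$ whose constant term represents $\omega^n$. Up to signs, $D\mapsto\iota_D\theta$ is a chain map
$$C^\bullet[[\hbar]]\to C_{2n-\bullet}[[\hbar]].$$
It is a quasi-isomorphism modulo $\hbar$ by Lemma 4(a). Lemma 3(a), applied to its cone, shows that it is a quasi-isomorphism. Inverting $\hbar$ finishes the proof. ∎

We record one further consequence. Put $d_c=[\pi+c,-]$. Lemma 5(b) and equality in (6) give
$$\dim H^k\big(HH^\bullet(A),d_c\big)=\dim H^k_{CR}=\dim_KHH^k(\mathcal A). \tag{8}$$
So **Lemma 3(b) also applies to the cochain complex of every quantization.**

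## 5. Proof of Theorem B

### 5.1. The invariant algebra

**Lemma 6.** *For a $G$-invariant Fedosov product $\star$, the algebra $\mathcal O^G((\hbar))$ satisfies the conclusions of Theorem A.*

*Proof.* Let $\mathcal A=\mathcal O((\hbar))\rtimes G$ and $e=|G|^{-1}\sum_g g$, so that $\mathcal O^G((\hbar))\cong e\mathcal Ae$. It is known that $\mathcal Ae\mathcal A=\mathcal A$. In the affine case this is [DE, §2]. We recall the argument in the smooth case.

Choose a small $G_x$-invariant neighbourhood $U$ of a point $x$, disjoint from its other translates. By the equivariant quantum Darboux theorem, $\star$ is equivariantly isomorphic on $U$ to the Moyal product, with $G_x$ acting linearly and faithfully. The crossed product of the Weyl algebra with $G_x$ is simple. Hence there are $u_r,v_r\in C^\infty(U)((\hbar))$ with $\sum_ru_r\star g(v_r)=\delta_{g,1}$ for $g\in G_x$. For a real $G_x$-invariant cutoff function $\rho$ supported in $U$,
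$$\sum_r(\rho\star u_r)\,e\,(v_r\star\rho)=|G|^{-1}\rho\star\rho .$$
By compactness, a finite sum of such elements is invertible. This proves $\mathcal Ae\mathcal A=\mathcal A$.

Hochschild (co)homology, the cap product and $HP$ are Morita invariant. The comparison maps and homotopies are finite expressions in the product and in a relation $1=\sum u_rev_r$, so they apply to our completed complexes. ∎

In the rest of this section, $(\mathcal A,m)$ is either of the algebras in Theorem B, and $\delta=\delta_m$. We use only the conclusions of Theorem A.

### 5.2. One-parameter deformations

Let $\mu$ be any deformation of $m$ over $R_N=K[t]/t^N$. The $t$-adic filtration shows that $\dim_KHH_\bullet(\mu)\le N\beta$ and that $HH_k(\mu)=0$ for $k>2n$. Lemmas 1 and 2 give
$$N\beta=\dim_KHP(\mu)\le\dim_KHH_\bullet(\mu).$$
So the dimension is exactly $N\beta$. The same argument applies to each truncation of $\mu$.

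Counting dimensions in the long exact sequence of
$$0\to C_{\bullet,R_{N-1}}\xrightarrow{\,t\,}C_{\bullet,R_N}\to C_{\bullet,K}\to0$$
shows that its connecting maps vanish. Thus $\theta$ lifts to a cycle for $\mu$. Cap product with the lift is a quasi-isomorphism, because it is one modulo $t$. Hence
$$\dim_KHH^\bullet(\mu)=\dim_KHH_\bullet(\mu)=N\beta. \tag{9}$$
Counting dimensions again, all connecting maps of the sequence
$$0\to C^\bullet_K\xrightarrow{\,t^{N-1}\,}C^\bullet_{R_N}\to C^\bullet_{R_{N-1}}\to0 \tag{10}$$
vanish.

### 5.3. Vanishing of obstructions

Choose any contraction $(\mathbf i,\mathbf p,\mathbf h)$ of $(C^\bullet_K,\delta)$ onto $HH^\bullet(\mathcal A)$. There is a unique formal power series $x(y)$ in $y\in HH^2(\mathcal A)$, with coefficients in $C^2_K$ and no constant term, satisfying Kuranishi's equation
$$x=\mathbf iy-\tfrac12\mathbf h[x,x]. \tag{11}$$

**Proposition 7.** *The product $m+x(y)$ is associative.*

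*Proof.* We must show that $Q=\delta x+\frac12[x,x]$ vanishes. Since $K$ is infinite, it suffices to check this on each line $y=tv$. The identities $\delta\mathbf i=0$ and $\mathbf h\delta\mathbf h=\mathbf h$, together with (11), give $\mathbf hQ=0$.

Suppose $Q=t^NQ_N+\cdots$ with $Q_N\ne0$. Then $N\ge2$, and $m+x$ is a deformation over $R_N$. Differentiating in $t$ gives
$$\delta\dot x+[x,\dot x]\equiv Nt^{N-1}Q_N\pmod{t^N}.$$
So $\dot x$ is a cocycle over $R_{N-1}$, and the connecting map of (10) sends its class to $[NQ_N]$. Hence $Q_N$ is $\delta$-exact. It follows that
$$Q_N=(\mathbf{ip}+\delta\mathbf h+\mathbf h\delta)Q_N=0,$$
a contradiction. ∎

### 5.4. Universality and freeness

We argue by induction along small extensions $R\to R/(\epsilon)$ of Artinian rings, where $\epsilon\mathfrak m_R=0$. The complete case follows by passing to the limit.

*Every deformation is induced from $m+x(y)$.* Two deformations that agree modulo $\epsilon$ differ by $\epsilon\xi$, where $\xi$ is a cocycle. Write $\xi=\mathbf iw+\delta\phi$. The first term is absorbed by changing $y$ by $\epsilon w$, and the second by an equivalence.

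*Freeness.* By the perturbation lemma, the chain complex of $m+x(y)$ contracts onto $HH_\bullet(\mathcal A)[[y]]$, with differential a finite matrix $\Delta(y)$ of power series. This contraction commutes with local base change. By (9), $\Delta(tv)\equiv0$ modulo $t^N$ for all $v$ and $N$. Hence $\Delta=0$. The same argument applies to cochains. This proves part (2), and shows that these groups commute with base change.

*Uniqueness of the classifying map.* Suppose $y,y'\in HH^2(\mathcal A)\otimes\mathfrak m_R$ give deformations related by an equivalence $\Phi$. By induction, $y'=y+\epsilon w$. Modulo $\epsilon$, the logarithm of $\Phi$ is then a derivation. It lifts to a derivation of $m+x(y)$, because $HH^1$ commutes with base change. After composing with the inverse of its exponential, we may assume $\Phi=1+\epsilon\phi$. Then $\mathbf iw$ is exact, so $w=0$. This proves part (1). ∎

## 6. Proof of Theorem C

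Theorem B produces deformations with formal parameters. We now show that the variables in $\mathfrak c$ can be given arbitrary complex values.

In this section $\delta=[m_0,-]$ and $H=HH^\bullet(A)$. Let $m^0$ be the quantization given by an invariant Fedosov product.

Apply Lemma 3(b) to the cochains of $m^0$, as (8) permits. By Lemma 5, $d_0=[\pi,-]$ preserves $\ell$ and has cohomology $E=H^\bullet_{CR}$. Choose $(j,q,\kappa)$ to preserve $\ell$. Since $H^1$ has no twisted part, $j$ restricts to the inclusion on $\mathfrak c$.

### 6.1. Existence

Use the resulting contraction in (11). Put $z(y)=\hbar^{-1}x(\hbar y)$ and $T=\hbar\mathbf h$. Then
$$z=\mathbf iy-\tfrac12T[z,z]. \tag{12}$$
The operators $\mathbf i$ and $T$ are power series in $\hbar$, so $z\in C^2[[\hbar,y]]$. By Proposition 7, the product $m^y=m^0+\hbar z(y)$ is associative.

Write $y=a+c$, with $a\in H^2(M)^G$ and $c\in\mathfrak c$. We claim that
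$$z\in C^2[c][[\hbar,a]]. \tag{13}$$

Let $z_r$ be the part of $z$ of total degree $r$ in $(\hbar,a)$. In degree zero, (12) reads
$$z_0=ic-\tfrac12i\kappa p[z_0,z_0].$$
By Lemma 5(c), $p[ic,ic]=[c,c]=0$. So the unique solution without constant term is $z_0=ic$.

For $r\ge1$, equation (12) has the form
$$(1+U_c)z_r=\text{a polynomial expression in }\hbar,a,c,z_0,\dots,z_{r-1},$$
where $U_c=i\kappa p\,[ic,-]$ is linear in $c$.

Put $\nu_c=\kappa[c,-]$, acting on $H^2$. By Lemma 5 it strictly raises $\ell$, which takes only the values $0$ and $2$ on $H^2$. Thus $\nu_c^2=0$. We have $U_ci=i\nu_c$, and $U_c$ takes values in $i(H^2)$, so $U_c^3=0$. Therefore
$$(1+U_c)^{-1}=1-U_c+U_c^2$$
is polynomial in $c$. Induction on $r$ proves (13).

By (13), we may substitute any $c\in\mathfrak c[[\hbar]]$ and $a\in\hbar H^2(M)^G[[\hbar]]$, that is, any $y\in\mathcal P$. Substitution preserves associativity. The first-order term of $m^y$ is $m^0_1+i(y(0))$, which has class $\pi+y(0)$. So $m^y$ is a quantization with Dunkl parameter $y(0)$.

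### 6.2. Variation of the parameter

Fix $c\in\mathfrak c$. Let $m_1$ be the common first-order term of the products $m^y$ with $y(0)=c$. For $w\in H^2_{CR}$, let $\zeta(w)$ be the derivative of $z|_{\hbar=0}$ at $c$ in the direction $w$. Differentiating (12) gives
$$\zeta(w)=i(1+\nu_c)^{-1}jw.$$
If $y(0)=c$ and $y'=y+\hbar^rw+O(\hbar^{r+1})$ with $r\ge1$, then
$$m^{y'}=m^y+\hbar^{r+1}\zeta(w)+O(\hbar^{r+2}). \tag{14}$$

Apply the perturbation lemma to $d_c=d_0+[c,-]$. It shows that $(1+\kappa[c,-])^{-1}j$ is a quasi-isomorphism from $E$, with some differential, to $(H,d_c)$. By (8), applied to $m^c$, that differential is zero. Consequently
$$w\mapsto[\zeta(w)]\quad\text{is an isomorphism}\quad H^2_{CR}\to H^2(H,d_c). \tag{15}$$

### 6.3. Every quantization occurs

Let $m$ have parameter $c$. Its first-order term is cohomologous to $m_1$. After an equivalence we may therefore assume $m\equiv m^c$ modulo $\hbar^2$.

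Suppose inductively that $m=m^y+\hbar^{r+1}\xi+\hbar^{r+2}\eta+\cdots$, with $r\ge1$. Comparing the associativity equations of $m$ and $m^y$ gives
$$\delta\xi=0,\qquad [m_1,\xi]+\delta\eta=0.$$
So $d_c[\xi]=0$. By (15), we can write
$$\xi=\zeta(w)+[m_1,v]+\delta\phi,\qquad v,\phi\in C^1,\quad\delta v=0.$$
Apply the equivalence $\exp(\hbar^rv+\hbar^{r+1}\phi)$ to $m$. By (14), the result agrees with $m^{y+\hbar^rw}$ modulo $\hbar^{r+2}$.

The successive equivalences and parameters converge $\hbar$-adically. Hence $m$ is equivalent to some $m^y$.

### 6.4. Distinct parameters are inequivalent

Suppose $e^{\operatorname{ad}X}m^y=m^{y'}$ with $y\ne y'$. Equivalences preserve the Dunkl parameter, so $y'-y=\hbar^rw+\cdots$ with $r\ge1$ and $w\neq0$. Since $e^{\operatorname{ad}X}-1=(1+O(\hbar))\operatorname{ad}X$, equation (14) gives
$$[X,m^y]=\hbar^{r+1}\zeta(w)+O(\hbar^{r+2}).$$
Write $X=\hbar^sv+\hbar^{s+1}\phi+\cdots$ with $1\le s\le r$, allowing $v=0$. Then
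$$[X,m^y]=-\hbar^s\delta v-\hbar^{s+1}\big([m_1,v]+\delta\phi\big)+\cdots.$$

If $s<r$, both displayed coefficients vanish. By Lemma 3(b), $v$ is then the constant term of a derivation $\tilde v$ of $m^y$. Replacing $e^X$ by $e^Xe^{-\hbar^s\tilde v}$ increases $s$.

We may therefore assume $s=r$. Then $\delta v=0$ and $[\zeta(w)]=-d_c[v]$, which contradicts (15). ∎

## 7. Two consequences

A *trace* on $\mathcal A$ is a $K$-linear form on $HH_0(\mathcal A)$.

**Corollary 8.** *In the smooth case, the following hold for every quantization.*

1. *The dimension of the space of traces is the number of $G$-orbits of sectors.*
2. *Some trace $\tau$ maps $A[[\hbar]]$ to $\mathbb C[[\hbar]]$ and satisfies $\tau(\sum_ga_gg)\equiv\int_Ma_1\,\omega^n$ modulo $\hbar$.*
3. *A trace is determined by its values on idempotent matrices over $A[[\hbar]]$.*

*Proof.* (1) Each sector is closed and symplectically oriented, so $\dim H^{2n}_{CR}$ is the number of orbits of sectors. Apply Theorem A.

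(2) Integration over the untwisted sector is a linear form on $HH_0(A)$. It kills the image of $L_\pi$ by Stokes' theorem, and the image of $L_c$ by Lemma 5(a). It therefore descends to $E_0$. Compose it with the map $\mathbf p$ of Lemma 3(b).

(3) The Chern character $K_0(A)\otimes\mathbb C\to HP_0(A)$ is an isomorphism, by results of Baum–Connes and Brylinski; see [So, Theorem 2.23]. Idempotents lift from $A$ to $A[[\hbar]]$. By Lemma 2 and Nakayama's lemma, the Chern characters of the lifts generate $HP_0(A[[\hbar]],m)$. By (7) they span $HP_0(\mathcal A)$. This space surjects onto $HH_0(\mathcal A)$ by Lemma 1 and Theorem A. ∎

**Corollary 9.** *Let $G\subset Sp(V)$ be any finite group. Let $\mathsf H_c$ be the symplectic reflection algebra over $\mathbb C$ given by (1) with $\hbar=1$. For every $c$, the dimension of $HH_k(\mathsf H_c)$ is the number of conjugacy classes of elements $g\in G$ with $\dim V^g=k$.*

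*Proof.* By the Poincaré–Birkhoff–Witt theorem [EG, Theorem 1.3], the relations (1) define a product on $A[\hbar]$. It is homogeneous when $\deg V^*=1$ and $\deg\hbar=2$. Its completion is a quantization, so Lemma 3(b) applies to its chains.

Choose the two initial contractions to be homogeneous. Then $\mathbf i,\mathbf p,\mathbf h$ are homogeneous. The spaces $C_k$ and $E_k$ are nonnegatively graded, so a homogeneous Laurent series with coefficients in them is a Laurent polynomial. The contraction therefore restricts to $C_\bullet[\hbar^{\pm1}]$, and we may set $\hbar=1$. This gives $HH_k(\mathsf H_c)\cong E_k\cong H^{2n-k}_{CR}$, which has the stated dimension. ∎
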